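\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\e{\varepsilon}
\def\p{\partial}
\def\cH{\mathcal H}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cR{\mathcal R}
\def\cL{\mathcal L}
\def\cX{\mathcal X}
\def\cF{\mathcal F}
\def\cJ{\mathcal J}
\def\cE{\mathcal E}
\def\In{\mathsf I}
\def\Out{\mathsf O}
\def\la{\lessapprox}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Asymptotic stability and modified scattering for multi-kinks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35L71; 35B40; 35C08}
\keywords{Scalar field equation, multi-kinks, Jost solutions, modified scattering}

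\begin{abstract}
We study scalar field equations on the line near a superposition of $n\ge2$ kinks moving apart. If no kink has an internal mode or a threshold resonance, we prove that under small, smooth, localized perturbations the trajectories converge to straight lines, while the radiation decays like $t^{-1/2}$ and scatters with a logarithmic phase correction. No symmetry, integrability, flatness of the potential, or largeness of the relative speeds is required. All distinct speeds are allowed when the vacua have the same mass. Otherwise, as in the $\phi^6$ model, an explicit null set of speeds is excluded. The proof combines the plane wave structure of the distorted Fourier basis of each kink, a nonlinear correction of these plane waves, and the Doppler shift of the radiation trapped between the kinks.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

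\subsection{The equation}
This paper is about solutions of
\begin{equation}\tag{SF}\label{SF}
\Box\phi+U'(\phi)=0,\qquad \Box=\p_t^2-\p_x^2,\qquad (t,x)\in\R\times\R,
\end{equation}
which contain several kinks. The potential $U:\R\to[0,\infty)$ is smooth. We fix $n\ge2$ and zeros $\phi_0,\dots,\phi_n$ of $U$, with masses $m_j=U''(\phi_j)^{1/2}>0$, such that $\phi_{j-1}\ne\phi_j$ and $U>0$ strictly between them. Let $H_j$ be a monotone solution of $H''=U'(H)$ joining $\phi_{j-1}$ to $\phi_j$. We call it a kink whether it increases or decreases. It converges exponentially at $\pm\infty$, with all its derivatives. Given speeds and centers $p=(c_j,X_j)_{1\le j\le n}$, set
$$
\cH_p(x)=\phi_0+\sum_{j=1}^n\Big[H_j\Big(\frac{x-X_j}{(1-c_j^2)^{1/2}}\Big)-\phi_{j-1}\Big],\quad
\cH^1_p=\sum_{j=1}^n c_j\p_{X_j}\cH_p,\quad \mathbf H_p=(\cH_p,\cH^1_p).
$$
The linearized operators are $L_j=-\p_x^2+U''(H_j)$, and $L_jH_j'=0$. We assume that there is no internal mode and no threshold resonance: for each $j$,
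\begin{equation}\tag{S}\label{S}
L_jf=\omega^2f\ \text{ has no bounded solution $f\neq0$ if }\ 0<\omega\le\min(m_{j-1},m_j).
\end{equation}

\subsection{Previous results}
Near a vacuum, \eqref{SF} is a Klein--Gordon equation with quadratic and cubic terms. Its small solutions decay like $t^{-1/2}$ and have a logarithmic phase correction, see Delort \cite{De} and Lindblad and Soffer \cite{LS}. Germain, Pusateri and Rousset \cite{GPR} showed how to obtain such asymptotics in the presence of a generic potential, for the cubic Schr\"odinger equation, by means of the distorted Fourier transform. Their approach was developed in \cite{CP}, and carried over to quadratic Klein--Gordon equations and odd perturbations of a kink in \cite{GP,GPZ}.

For a single kink without symmetry, Kowalczyk, Martel, Mu\~noz and Van Den Bosch \cite{KMMV} proved local asymptotic stability in the energy space under a condition which implies \eqref{S}. One internal mode is allowed in \cite{CLY}. Decay rates and asymptotics were obtained by Kopylova and Komech \cite{KK} when the nonlinearity vanishes to high order at the vacua, and by Chen and L\"uhrmann \cite{CL} for the sine-Gordon kink, with a method designed to apply more generally.

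Less is known about several kinks. Chen and Jendrej \cite{CJ} constructed, for any distinct speeds and any shifts, \emph{pure multi-kinks}: solutions whose distance to $\mathbf H_{(c,b+ct)}$ in $H^1\times L^2$ tends to zero exponentially. For the sine-Gordon equation, asymptotics near multi-kinks follow from inverse scattering \cite{CLL}. For non-integrable dispersive equations, asymptotic stability of multi-solitons has been proved in a local sense \cite{MMT}, or when the radiation scatters linearly \cite{Pe,RSS,CJ2,CM}. We know of no earlier proof of modified scattering near a multi-soliton of a non-integrable equation on the line.

\subsection{Motivation}
Generic solutions of \eqref{SF} are expected to resolve into receding kinks and radiation. A basic question is whether this state is stable, and what the radiation looks like. The answer does not follow by superposing results on one kink. However far apart the kinks are, the radiation between them is reflected back and forth, with coefficients that are not small. On each crossing it interacts with the long-range field created by the rest of the radiation. Moreover, a wave emitted by one kink may have exactly the speed of the next one, and so reach it at the frequency where linear local decay is weakest.

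\subsection{Main result}
Let $c_1<\dots<c_n$ and $c_j=\tanh y_j$. \emph{Sector} $j$ is the region between the kinks $j$ and $j+1$; sectors $0$ and $n$ are unbounded. Put $\Delta_j=y_{j+1}-y_j$. The \emph{thresholds} of kink $j$ are $m_{j-1}$ and $m_j$. A \emph{walk} of length $s$ is a sequence $j_0,\dots,j_s$ in $\{1,\dots,n\}$ with $|j_l-j_{l-1}|=1$. To a walk and a frequency $\omega_0$ we associate
\begin{equation}\label{walk}
\omega_l=\omega_{l-1}\cosh\Delta_i+\sqrt{\omega_{l-1}^2-m_i^2}\,\sinh\Delta_i,\qquad i=\min(j_{l-1},j_l).
\end{equation}
A wave received by kink $j_{l-1}$ at frequency $\omega_{l-1}$ was emitted by kink $j_l$ at frequency $\omega_l$. Our condition on the speeds is:
\begin{equation}\tag{NR}\label{NR}
\begin{array}{c}
\text{if $s\ge1$, $\omega_0$ is a threshold of kink $j_0$, and all the square roots}\\
\text{in \eqref{walk} are real, then $\omega_s$ is not a threshold of kink $j_s$.}
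\end{array}
\end{equation}

\begin{thm}\label{main}
Assume \eqref{S}. Let $-1<c^0_1<\dots<c^0_n<1$ satisfy \eqref{NR}, let $b^0\in\R^n$, and let $\theta>0$ be small enough. There exist $N\in\mathbb N$ and $\nu,\e_0>0$ with the following property. Let $t_0\ge1$, and let $\phi$ solve \eqref{SF} with
\begin{equation}\label{data}
\begin{gathered}
(\phi,\phi_t)(t_0)=\mathbf H_{(c^0,\,b^0+c^0t_0)}+(u_0,u_1),\\
\e:=\|(t_0+\jb x)^2(u_0,u_1)\|_{H^N\times H^{N-1}}+e^{-\nu t_0}\le\e_0 .
\end{gathered}
\end{equation}
Then, for $t\ge t_0$ and with constants independent of $t_0$:
\begin{itemize}
\item (\emph{Convergence and decay}). There are $c^\infty,b^\infty\in\R^n$ with $|c^\infty-c^0|+|b^\infty-b^0|\lesssim\e$ such that $\phi_{\rm rad}=\phi-\cH_{(c^\infty,\,b^\infty+c^\infty t)}$ satisfies
$$
\|(\phi_{\rm rad},\p_{t,x}\phi_{\rm rad})(t)\|_{L^\infty(\R)}\lesssim\e t^{-1/2}.
$$
\item (\emph{Improved decay near the kinks}). For all $j$ and $R>0$,
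$$
\|(\phi_{\rm rad},\p_{t,x}\phi_{\rm rad})(t)\|_{L^\infty(|x-c_j^\infty t|\le R)}\lesssim_R\e t^{-1+2\theta}.
$$
\item (\emph{Modified scattering}). There is a continuous $W:\R\to\mathbb C$, vanishing at the points $\operatorname{artanh}c_j^\infty$, with $|W(\eta)|\lesssim\e e^{-10|\eta|}$, such that uniformly in $x$
\begin{equation}\label{asym}
\phi_{\rm rad}=\mathbf 1_{|x|<t}\,\rho^{-1/2}\Im\Big(W(\eta)\,e^{im_j\rho+i\Gamma_j|W(\eta)|^2\log\rho}\Big)+O(\e t^{-2/3}).
\end{equation}
Here $(t,x)=(\rho\cosh\eta,\rho\sinh\eta)$, $j$ is the number of speeds $c_i^\infty<x/t$, and
$$
\Gamma_j=\frac{U^{(4)}(\phi_j)}{16m_j}-\frac{5U'''(\phi_j)^2}{48m_j^3}.
$$
\end{itemize}
\end{thm}

\begin{cor}\label{pure}
Assume \eqref{S}, and let $\phi_*$ be a pure multi-kink whose speeds satisfy \eqref{NR}. If $\jb x^2(\phi-\phi_*,\p_t\phi-\p_t\phi_*)(0)$ is small enough in $H^N\times H^{N-1}$, then the conclusions of Theorem \ref{main} hold for the solution $\phi$, with some $t_0$ and $\e\le\e_0$.
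\end{cor}

Some remarks on the statement are in order.

\begin{enumerate}
\item \emph{Checking \eqref{S}.} For a kink $H$ whose smaller mass is $m$, let $V_*=(U'^2/U-U'')(H)$. Then \eqref{S} holds if $V_*\ge m^2$ and $V_*\not\equiv m^2$. Indeed, if $f$ is a bounded solution, so is $h=f'-fH''/H'$ for the equation $h''=(V_*-\omega^2)h$. Hence $h^2$ is convex and bounded, which forces $h=0$ and then $f=0$. This factorization is the one used in \cite{KMMV}, and the criterion covers all the kinks satisfying their condition.

\item \emph{Equal masses.} The sequence \eqref{walk} increases geometrically. So \eqref{NR} holds for \emph{all} speeds if the masses are equal. An example is the double sine-Gordon potential $U=w+aw^2$, with $w=1-\cos\phi$ and $a>0$, for which $V_*=1+aw^2+a^2w^2(2-w)/(1+aw)$. In general \eqref{NR} excludes locally finitely many equations, each strictly monotone in some $\Delta_i$, hence a closed null set.

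\item \emph{The $\phi^6$ model.} For $U=\frac12\phi^2(1-\phi^2)^2$ one has $V_*=1+3H^4$. At the vacuum $0$, $m=1$ and $\Gamma=-3/2$. At $\pm1$, $m=2$ and $\Gamma=-12$. The theorem applies to every chain of kinks and antikinks such that $\cosh(l\Delta_j)\ne2$ for all $l\in\mathbb N$ and all $1\le j<n$ with $\phi_j=0$.

\item \emph{Sharpness.} The rate $t^{-1/2}$ is attained unless $W\equiv0$. In that case the proof shows that the radiation tends to zero in the energy norm.

\item \emph{What is not covered.} We do not treat the speeds which violate \eqref{NR}, nor internal modes or resonances, so the $\phi^4$ model is excluded. The number $N$ has not been optimized.
\end{enumerate}

\subsection{Ideas of the proof}

\subsubsection{Flat equations in the sectors}
We start from the main observation of \cite{GPR}. On each side of a generic potential, the distorted Fourier basis consists of plane waves up to localized terms, and it vanishes at the threshold. The nonlinear problem thus splits into flat problems on half-lines, coupled through the scattering matrix, and the vanishing tames the coupling. With several moving kinks there is no global distorted Fourier transform, so we use this structure in the rest frame of each kink. In each sector the radiation solves a flat Klein--Gordon equation with sources near the two kinks. Given improved local decay, as in \cite{CP,LLS}, these sources are harmless. A normal form \cite{Sh}, the boost field, and an ODE along rays \cite{De,LS,IT} then give the asymptotics.

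\subsubsection{The Doppler cascade}
The main task is to prove the local decay. We attach incoming and outgoing amplitudes to each kink, which are holomorphic in the time frequency. They are related at a kink by its Green function. To relate them across a sector we test the equation against a plane wave with nonlinear corrections. One of these is a phase, analogous to the scalar factor $\delta$ in the work of Deift and Zhou \cite{DZ}. This gives a functional equation in which frequencies are moved by \eqref{walk}; compare the Galilean shifts in \cite{Pe,CM}. Its coefficients are not small. However, after $\delta\log T$ iterations all frequencies exceed a power of $T$, and smoothness takes over. The total cost is $T^{C\delta}$.

\subsubsection{The bootstrap argument}
We write $(\phi,\phi_t)=\mathbf H_{p(t)}+(u,\tilde u)$, with the usual conditions
\begin{equation}\label{orth}
\int\big(u\,\p_p\cH^1_p-\tilde u\,\p_p\cH_p\big)\,dx=0 .
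\end{equation}
Let $\varpi_j=\operatorname{sech}(\nu(x-X_j(t)))$ and $\varpi=\sum_j\varpi_j$. The symbol $\p^{\le l}$ stands for all space-time derivatives of order at most $l$. We assume that for $t,S\in[t_0,T]$
\begin{gather}
|c-c^0|+t^{-1}|X-b^0-c^0t|+t^{1/2}\|\p^{\le2}u(t)\|_{L^\infty}\le\e^{1/2},\label{B1}\\
\|t\varpi\,\p^{\le10}u\|_{L^2([t_0,S]\times\R)}\le\e S^\theta.\label{B2}
\end{gather}
We will improve the right-hand sides to $C\e$ and $C\e S^{\theta/2}$. The parameters are chosen in the order $\nu,\theta,\delta,N,\e_0$. In particular $t_0\ge\nu^{-1}|\log\e_0|$ is as large as we wish, so this closes the bootstrap. On $[t_0,t_0+1]$ the improved bounds follow from local theory, and we assume $T\ge t_0+1$.

\subsubsection{Structure of the proof}
\begin{itemize}
\item Section \ref{secspec} describes the Green function of a kink and the maps \eqref{walk}.
\item Section \ref{secprel} contains the modulation equations, the normal form and the $H^N$ estimate.
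\item Section \ref{secw} controls the boost field, and Section \ref{secp} improves \eqref{B1}.
\item Section \ref{seccross} follows a wave across a sector, and Section \ref{secloc} improves \eqref{B2}.
\end{itemize}

\section{Spectral theory}\label{secspec}

\subsection{Jost solutions and the Green function}
For $\Im\omega>0$ and a mass $m$, let $k=\sqrt{\omega^2-m^2}$ with $\Im k>0$. Equivalently,
\begin{equation}\label{zeta}
\omega=m\cosh\zeta,\quad k=m\sinh\zeta,\quad \zeta=\zeta_1+i\zeta_2,\quad \zeta_1>0,\quad0<\zeta_2<\pi .
\end{equation}
Note that $\Im k\ge\Im\omega$. We write $k_j$ when $m=m_j$, and set
$$\Lambda_j(\omega)=1+|k_{j-1}|^{-1}+|k_j|^{-1}.$$

Fix a kink $H$, drop its index, and denote its masses and wave numbers by $m_\pm,k_\pm$. For $D$ large, let $Q>0$ be obtained by gluing $|H'|$ on $|\xi|\le D-2$ to its leading exponentials on $|\xi|\ge D-1$. Then $V^D=Q''/Q$ equals $m_\pm^2$ for $\pm\xi\ge D-1$, and $V^D-U''(H)=O(e^{-c(D+|\xi|)})$. Let $G(\omega;\xi,\xi')$ be the kernel of $(-\p_\xi^2+V^D-\omega^2)^{-1}$.

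\begin{lem}\label{green}
For $D$ large, $\Im\omega>0$ and $|\xi|,|\xi'|\le D$,
$$
|\omega^2G|\lesssim (D\jb\omega)^Ce^{-|\xi-\xi'|\Im\omega},\qquad |\p_\omega(\omega^2G)|\lesssim (D\jb\omega)^C\Lambda(\omega),
$$
and the same bounds hold for $\p_{\xi'}G$. Moreover $|G|\lesssim|\omega|^{-1}$ for $|\omega|\ge C$, uniformly in $D$.
\end{lem}

\begin{proof}
Let $\vartheta(\xi)=k_\pm\xi$ for $\pm\xi\ge0$. The Jost solutions are $f_\pm=e^{\pm i\vartheta}h_\pm$, with $h_\pm=1$ for $\pm\xi\ge D$. Put $d_k(x)=(e^{2ikx}-1)/(2ik)$. For $\xi\ge0$ and $\xi\le0$ respectively,
\begin{align*}
h_+(\xi)&=1+\int_\xi^\infty d_{k_+}(\xi'-\xi)(V^D-m_+^2)h_+\,d\xi',\\
h_+(\xi)&=h_+(0)-h_+'(0^-)\,d_{k_-}(-\xi)+\int_\xi^0d_{k_-}(\xi'-\xi)(V^D-m_-^2)h_+\,d\xi',
\end{align*}
where $h_+'(0^-)=h_+'(0^+)+i(k_+-k_-)h_+(0)$. For $x\ge0$ we have $|d_k|\le\min(x,|k|^{-1})$ and $|\p_kd_k|\le x^2$. Also $|k_+-k_-|\lesssim1$ and $|\p_\omega k_\pm|\lesssim\Lambda$. By Gronwall's lemma, $h_+$ and $h_+'$ are $O(D)$, and their $\omega$-derivatives are $O(D^2\Lambda)$. They are $O(1)$ if $\xi=0$ or if $|\omega|$ is large. The same holds for $h_-$. Since $G=f_-(\min(\xi,\xi'))f_+(\max(\xi,\xi'))/\mathcal W^D$, with $\mathcal W^D=f_-'f_+-f_-f_+'$, it remains to show that $|\mathcal W^D|\gtrsim|\omega|^2/\jb\omega$.

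We have $\mathcal W^D=-i(k_++k_-)+O(1)$. As $D\to\infty$, $\mathcal W^D$ converges locally uniformly on $\Im\omega\ge0$ to the Wronskian $\mathcal W$ of $L$. Now $\mathcal W\neq0$ for $\Im\omega>0$ because $L\ge0$, and for real $0<|\omega|\le\min m_\pm$ by \eqref{S}. For real $|\omega|>\min m_\pm$, a relation $f_+=af_-$ would give $\Re k_+=\Im(\bar f_+f_+')=-|a|^2\Re k_-$, which is impossible. Finally, near $0$ both Wronskians are holomorphic in $\omega^2$ and vanish at $0$. The convergence holds in a complex neighborhood, and the zero of $\mathcal W$ in $\omega^2$ is simple because $L$ is self-adjoint.
\end{proof}

\subsection{The Doppler maps}
For $y>0$ define
\begin{equation}\label{Om}
\begin{aligned}
\Omega_y&=\omega\cosh y+k\sinh y=m\cosh(\zeta+y),\\
\kappa_y&=\omega\sinh y+k\cosh y=m\sinh(\zeta+y)=k(\Omega_y).
\end{aligned}
\end{equation}
From $|\cosh\zeta|^2=\cosh^2\zeta_1-\sin^2\zeta_2$ and $|\sinh\zeta|^2=\sinh^2\zeta_1+\sin^2\zeta_2$ we get
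\begin{equation}\label{dop}
\begin{gathered}
\Im\Omega_y\ge e^y\Im\omega,\qquad \Im(\Omega_y-\omega)\ge\sinh y\,\Im k,\\
|\Omega_y|\ge\max(|\omega|\cosh y,\,m\sinh y),\qquad |\kappa_y|^2\ge|k|^2+m^2y^2 .
\end{gathered}
\end{equation}
Thus each $\omega_l$ in \eqref{walk} is a holomorphic function of $\omega=\omega_0$, from the upper half-plane to itself.

\begin{lem}\label{product}
For all speeds in a neighborhood of $c^0$, all walks of length $s\geq 0$, and $T\ge2$,
$$
\int_{\Im\omega=1/T}\ \prod_{l=0}^s\Lambda_{j_l}(\omega_l)^2\,\frac{|d\omega|}{\jb\omega^2}\le C^{s+1}\log T .
$$
\end{lem}

\begin{proof}
By \eqref{dop}, $|\omega_l|\gtrsim e^{cl}\jb\omega$ for $l\ge1$. So only a bounded number of factors can be large, and only for bounded $\omega$. On the closed half-plane, $\Omega_y$ is real only if $\omega$ and $k$ are real. Hence \eqref{NR} and compactness give $c>0$ such that, for each $\omega$, at most one $\omega_l$ is within $c$ of a threshold of kink $j_l$ or of its negative. It therefore suffices to treat one factor.

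The inverse of $\Omega_y$ is $\Omega\mapsto\Omega\cosh y-k(\Omega)\sinh y$. It is Lipschitz on the range of $\Omega_y$, which stays away from $[-m,m]$. So for real $a$ the set $\{\omega:|\omega_l-a|\le r\}$ has diameter $O(r)$. It does not meet the line of integration if $r<1/T$. Since $\Lambda^2$ is bounded by $C$ plus $C$ times the inverse distance to the signed thresholds, a dyadic sum concludes.
\end{proof}

\section{Preliminary results}\label{secprel}

\subsection{Modulation and decomposition into sectors}
Set $\ell(t)=\|\varpi\p^{\le5}u(t)\|_{L^2}+\e e^{-\nu t}$. By \eqref{B2},
\begin{equation}\label{ell}
\ell\lesssim\e t^{-1+\theta},\qquad \int_{t_0}^T\ell\lesssim\e,\qquad\int_t^T\ell^2\lesssim\e^2t^{-2+2\theta}.
\end{equation}
Let $\mu=(\dot c_j,\dot X_j-c_j)_j$. Then
$$
u_t=\tilde u-\mu\cdot\p_p\cH,\qquad \tilde u_t=u_{xx}-U'(\cH+u)+U'(\cH)+R-\mu\cdot\p_p\cH^1 .
$$
The interaction term $R=\sum_jU'(H_j)-U'(\cH)$, with each $H_j$ boosted and translated, is $O(e^{-4\nu t}\varpi^4)$ together with its derivatives in $x$ and $p$, if $\nu$ is small.

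We recall the standard derivation of the modulation equations, see \cite{KK,KMMV}. Up to $O(e^{-4\nu t})$, the matrix of the symplectic form on the vectors $\p_p\mathbf H$ is block diagonal. Its blocks are antisymmetric, with entries $\pm(1-c_j^2)^{-3/2}\|H_j'\|_{L^2}^2$. So \eqref{orth} determines $p(t)$ as long as $\varpi(u,\tilde u)$ is small. At time $t_0$ it changes the parameters by $O(\e t_0^{-2})$, which preserves \eqref{data} up to a constant. Now differentiate \eqref{orth} in time. The two vectors attached to a kink span the generalized kernel of its linearization. Hence the terms linear in $(u,\tilde u)$ and independent of $\mu$ cancel by \eqref{orth}, up to $O(e^{-4\nu t})$. What remains is an invertible linear system for $\mu$, whose right side is localized and quadratic in $u$, up to $O(e^{-4\nu t})$. This system and its time derivatives give
\begin{equation}\label{mu}
|\p_t^{\le3}\mu|\lesssim\ell^2 .
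\end{equation}
Consequently
\begin{equation}\label{equ}
\Box u+U'(\cH+u)-U'(\cH)=f,\qquad |\p_t^{\le2}\p_x^lf|\lesssim_l\ell^2\varpi^4 .
\end{equation}

We freeze the parameters at time $T$: let $\tanh y_j=c_j(T)$ and $\bar X_j(t)=X_j(T)+c_j(T)(t-T)$. By \eqref{ell} and \eqref{mu},
\begin{equation}\label{lines}
t\,|c_j(t)-\tanh y_j|+|X_j(t)-\bar X_j(t)|\lesssim\e^2t^{-1+2\theta}.
\end{equation}
In particular $\bar X_j(0)=b_j^0+O(\e)$, and the first two terms in \eqref{B1} are $O(\e)$. From now on $\varpi_j$ is centered at $\bar X_j$, which gives an equivalent weight. The rest frame of kink $j$ is
$$\tau_j=t\cosh y_j-x\sinh y_j,\qquad \xi_j=x\cosh y_j-t\sinh y_j,$$
and the line $x=\bar X_j(t)$ is $\xi_j=\beta_j$, with $\beta_j=O(1)$.

Let $\chi_*$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, with values in $[0,1]$. Let $\chi_j=\chi_*(x-\bar X_j)\chi_*(\bar X_{j+1}-x)$, with one factor omitted if $j=0$ or $n$. Then $v_j=\chi_ju$ solves
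\begin{equation}\label{eqv}
(\Box+m_j^2)v_j=\cN_j(v_j)+g_j,\qquad \cN_j(v)=m_j^2v-U'(\phi_j+v)=\alpha_jv^2+O(v^3).
\end{equation}
Here $g_j=\chi_jf+\varpi^4\,b\cdot\p^{\le1}u$, where $b$ is a smooth function of $(t,x,p,u)$ with bounded derivatives. Thus
\begin{equation}\label{g}
\|\varpi^{-3}\p^{\le2}g_j\|_{L^2_x\cap L^\infty_x}\lesssim\ell .
\end{equation}
When we work in one sector we drop the index, and write the formulas for $m=1$, with $P=\Box+1$. A dilation reduces to this case and affects only constants.

\subsection{The normal form}
We use the transformation of Shatah \cite{Sh}. Let $K$ be the bilinear multiplier in $x$ with symbol $(3+4\eta_1^2+4\eta_1\eta_2+4\eta_2^2)^{-1}$, and
$$B(f,h)=K(f,h)+2K(f_x,h_x)+2K(f_t,h_t).$$
Since $4\jb{\eta_1}^2\jb{\eta_2}^2-(1-2\eta_1\eta_2)^2=3+4\eta_1^2+4\eta_1\eta_2+4\eta_2^2$, one finds
\begin{multline}\label{NF}
PB(f,h)=fh+B(Pf,h)+B(f,Ph)\\+4K(Pf,Ph)-4K(Pf,\jb{\p_x}^2h)-4K(\jb{\p_x}^2f,Ph),
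\end{multline}
where $\jb{\p_x}^2=1-\p_x^2$. We have $K(f,h)(x)=\iint\mathcal K(a,b)f(x-a)h(x-b)\,da\,db$, and $\mathcal K$ is a Bessel potential in the plane. Both $\mathcal K$ and $\nabla\mathcal K$ are integrable against $e^{c(|a|+|b|)}$. Hence $K$ obeys the H\"older and tame estimates of a product, and absorbs one $x$-derivative of either argument. Polynomial weights, or exponential weights with small rate, can be moved from one argument to the other.

\subsection{Sobolev estimate}

\begin{prop}\label{sob}
On $[t_0,T]$, $\|\p^{\le N}u\|_{L^2}\lesssim\e t^\theta$ and $\|\jb x^2\p^{\le N}u\|_{L^2}\lesssim\e t^3$.
\end{prop}

\begin{proof}
Let $\cE=\|(u,u_t)\|_{H^N\times H^{N-1}}$ and $u^\sharp=u-\sum_j\alpha_jB_j(v_j,v_j)$, where $B_j$ is the operator $B$ for the mass $m_j$. By \eqref{B1} and \eqref{eqv}, replacing $u$ by $u^\sharp$ changes $\cE$ by $O(\e^{1/2}(\cE+\e))$. Let $M=1+\sum_j(m_j^2-1)\chi_j$. We claim that
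$$
(\Box+M)u^\sharp=(M-U''(\cH))u^\sharp+F,\qquad \|F\|_{H^{N-1}}\lesssim(\e t^{-1}+\ell)\cE+\ell^2 .
$$
Indeed, \eqref{NF} cancels the terms $\alpha_jv_j^2$. In the remaining terms, eliminate $u_{tt}$ by \eqref{equ} and let $K$ absorb one derivative, so that only $\p^{\le1}u$ appears. Terms that are at least cubic contribute $\e t^{-1}\cE$. The others contain $f$, or are quadratic and carry a weight $\varpi^2$; they contribute $\ell\cE+\ell^2$. This includes $(M-m_j^2)B_j(v_j,v_j)$, because if $\chi_j(x)\ne1$ and $v_j(x-a)\neq0$, then $x-a$ is within $|a|+2$ of a kink.

Let $A=\frac1{2n}\sum_j\tanh(\nu(x-\bar X_j))$. Then $|A|\le\frac12$, $A_x\approx\varpi^2$ and $|A_t|\le A_x\max_j|c_j(T)|$. If $(\Box+M)w=h$, then
\begin{multline*}
\frac d{dt}\int\tfrac12(w_t^2+w_x^2+Mw^2)+Aw_tw_x
=\int A_tw_tw_x-\tfrac12A_x(w_t^2+w_x^2)\\+\int\tfrac12(M_t+(AM)_x)w^2+h(w_t+Aw_x).
\end{multline*}
The first integral on the right is at most $-c\|\varpi(w_t,w_x)\|_{L^2}^2$. Sum over $w=\p_x^lu^\sharp$, $l\le N-1$. Since $M-U''(\cH)=O(\varpi^4)$, Cauchy--Schwarz leaves the error $C\|\varpi u^\sharp\|^2_{H^{N-1}}$ from the linear terms. By interpolation it is absorbed by the negative term, up to $C\|\varpi u^\sharp\|_{L^2}^2\lesssim\ell^2$. Gronwall's lemma gives $\cE\lesssim\e t^{C\e}$. Time derivatives of $u$ and $\mu$ are then bounded inductively from their equations.

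The weighted bound follows for $|x|\le2t$. For $|x|\ge2t$, apply the energy inequality to the derivatives of $\phi-\phi_n$, or $\phi-\phi_0$, on the domain of dependence of $\{|x|\sim2^i\}$. The data have size $\e_i2^{-2i}$ with $\sum\e_i^2\lesssim\e^2$. The time interval has length $O(2^i)$, so the Gronwall factor is bounded.
\end{proof}

\subsection{Notation and interpolation}
We write $A\la B$ if $A\lesssim t^{C\theta}B$ with $C$ an absolute constant. By $t\sim S$ we mean $t\in[S/2,S]\cap[t_0,T]$, where $t_0+1\le S\le T$. We write
$$h=\cO(a)\quad\text{if}\quad\|h\|_{L^2_{t,x}(t\sim S)}\la\e S^{1/2-a}\ \text{ for all }S.$$
Thus $\|h(t)\|_{L^2}\la\e t^{-a}$ on average. For instance $\varpi^{-3}g=\cO(3/2)$.

Suppose that a function is bounded in $L^2$ by $\e S^{-a}$, $|a|\le10$, on a slab or a parallelogram with sides $\gtrsim1$ in $\{t\le S\}$, and that its derivatives of order up to $N/2$ are $O(\e S^C)$ in $L^2$. If $N$ is large, interpolation bounds its derivatives of order up to $100$ by $C\e S^{-a+\theta/4}$. Bounds at fixed time are treated on unit time intervals. Proposition \ref{sob} supplies the high order bounds in all cases below. We say that an estimate holds \emph{with derivatives} when it holds for the bounded number of derivatives that we use.

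\section{Weighted estimate}\label{secw}

Fix a sector. Let $Z=t\p_x+x\p_t$ and $Y=Zv$, so that
\begin{equation}\label{eqY}
PY=\cN'(v)Y+Zg .
\end{equation}
In this section $(\tau,\xi)$ is the rest frame of either kink bounding the sector. Note that $Z=\tau\p_\xi+\xi\p_\tau$.

\begin{prop}\label{propY}
With derivatives, and for all $X\ge1$,
\begin{equation}\label{Y}
\|Y(t)\|_{L^2}\la\e,\qquad \|\p_\xi Y\|_{L^2(t\sim S,\ |\xi|\le X)}\la\e X^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal Y=\|(Y,Y_t)\|_{H^1\times L^2}$ and $Y^\sharp=Y-2\alpha B(v,Y)$. By \eqref{B1}, \eqref{ell} and \eqref{g}, the correction has energy norm $O(\e^{1/2}t^{-1/2}(\mathcal Y+\e t^\theta))$. By \eqref{NF},
$$
\|PY^\sharp-Zg\|_{L^2}\lesssim(\e t^{-1}+\ell)\mathcal Y+t\ell^2 .
$$
The last term comes from the products of $v$ and $Zg$, and its integral is $O(\e^2)$. Split $g$ into pieces localized near each kink, and write for each piece $Zg=\p_\xi(\tau g)+\xi g_\tau$. Lemma \ref{smooth}, \eqref{g} and Gronwall's lemma give $\mathcal Y\la\e$.

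Next multiply $Y^\sharp$ by a cutoff in $\xi/t$ which equals $1$ for $|\xi|\le ct$ and vanishes near the other kink. The commutator with $P$ is $\la\e/t$ in $L^2$. Lemma \ref{smooth} then bounds $\p_\xi Y^\sharp$ in $L^\infty_\xi L^2_\tau$ on $|\xi|\le ct$. The term $\p_\xi B(v,Y)$ is $\cO(1/2)$. For $X\gtrsim S$ the second bound follows from the first.
\end{proof}

\subsection{The light cone}
Let $\cR=\{|x|\le t-t^{1-\theta}/8\}$ and $\mathcal C=\{|x|\ge t-t^{1-\theta}/4\}$.

\begin{lem}\label{cone}
With derivatives, $\|v(t)\|_{L^2(\mathcal C)}\la\e/t$.
\end{lem}

\begin{proof}
Let $\lambda=t^2/x^2-1$. Computing $tY_x-xY_t$ gives
$$v+\lambda v_{xx}=\cN(v)+g+x^{-2}(tY_x-xY_t-tv_t+xv_x).$$
Let $h$ be $v$ times a cutoff equal to $1$ on $\mathcal C$ and supported in $|x|\ge t-t^{1-\theta}/2$. There $-1\le\lambda\le Ct^{-\theta}$ and $\lambda_{xx}=O(t^{-2})$. Multiply the equation for $h$ by $h$, integrate, and absorb $\cN(v)=O(\e^{1/2}v)$. We get
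$$\|h\|_{L^2}^2\lesssim t^{-\theta}\|h_x\|_{L^2}^2+\e^2t^{-2+C\theta}.$$
Since $\|h_x\|_{L^2}\le\|h\|_{L^2}^{1-1/N}\|h\|_{H^N}^{1/N}$, either $\|h\|_{L^2}\la\e/t$ or $\|h\|_{L^2}\lesssim t^{-\theta N/2}\|h\|_{H^N}$. Both suffice.
\end{proof}

\subsection{Vanishing near the kinks}
In $\cR$ we use the frame $\p_\rho$, $\p_\perp=\rho^{-1}Z$, in which $\Box=\p_\rho^2+\rho^{-1}\p_\rho-\p_\perp^2$. Here $\cosh\eta=t/\rho\la1$. Let $z=v_\rho+iv$. Then
\begin{equation}\label{z}
z_\rho=iz+\cN(v)+r,\qquad r=\rho^{-1}(Y_\perp-v_\rho)+g,\qquad z_\perp=\rho^{-1}(Y_\rho+iY).
\end{equation}
By \eqref{Y}, with derivatives,
\begin{equation}\label{r}
\|(r,z_\perp)(t)\|_{L^2\cap L^\infty(\cR)}\la\e/t .
\end{equation}
Let $E=|z|^2-2\int_0^v\cN\approx|z|^2$. Then $E_\rho=2v_\rho r$ and $E_\perp=O(|z||z_\perp|)$. Let $d$ be the minimum of $t$ and of the distance from $x$ to the kinks bounding the sector. Note that $d\gtrsim1$ on the support of $v$.

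\begin{lem}\label{vanish}
With derivatives, $|v|\la\e d^{1/2}/t$ everywhere and $|z|\la\e d^{1/2}/t$ in $\cR$. Moreover, on each line $\xi=\mathrm{const}$,
\begin{equation}\label{trace}
\int_{t_0<t<T}\big(t^{1/4}|v|+|v_\xi|+tv^2+|vY|\big)\,d\tau\lesssim\e\jb\xi^6 .
\end{equation}
\end{lem}

\begin{proof}
We have $|\p_x\sqrt E|\la|r|+|z_\perp|$, and $E$ vanishes at the kinks. Cauchy--Schwarz gives the bound on $z$. Derivatives follow by induction from \eqref{z} and \eqref{r}. Outside $\cR$, use Lemma \ref{cone}.

For \eqref{trace} it suffices to show that, on the line,
$$\|Y\|_{L^2(t\sim S)}+S\|(v,v_\xi)\|_{L^2(t\sim S)}\la\e\jb\xi^3 .$$
If $\jb\xi\gtrsim S$ this follows from the pointwise bounds. Otherwise integrate along $\tau=\mathrm{const}$, starting from the kink, first $Y_\xi$ by \eqref{Y}, and then $v_\xi=(Y-\xi v_\tau)/\tau$. The points for which this segment leaves $\{t\sim S\}$ form a set of length $O(\jb\xi)$, where the pointwise bounds suffice.
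\end{proof}

\section{Pointwise estimate}\label{secp}

Let $\cX=iz\p_z-i\bar z\p_{\bar z}+\cN(\Im z)(\p_z+\p_{\bar z})$ be the vector field of the oscillator $\ddot v+v=\cN(v)$. Its classical normal form provides a polynomial $w_0=z+O(|z|^2)$ such that $\cX w_0=iw_0+i\Gamma|w_0|^2w_0+O(|z|^4)$. If $\cN=\alpha v^2+\alpha'v^3+\dots$, then $\Gamma=-\frac38\alpha'-\frac5{12}\alpha^2$, which after dilation is the constant in Theorem \ref{main}. In $\cR$ define
$$w=w_0+\frac{i\bar z}{4\rho},\qquad a(t,\eta)=\rho^{1/2}e^{-i\rho}w .$$
Since $v_\rho=\rho v_t/t+xY/(t\rho)$, \eqref{B1} and \eqref{Y} give $|a|\approx\rho^{1/2}|z|\lesssim1$.

\begin{prop}\label{ode}
If $(t',\eta)\in\cR$ and $t_0\le t'\le t''\le\min(2t',T)$, then
\begin{equation}\label{step}
a(t'',\eta)=a(t',\eta)\,e^{i\Gamma|a(t',\eta)|^2\log(t''/t')}+O(\e\, t'^{-1/5}).
\end{equation}
\end{prop}

\begin{proof}
The term $i\bar z/4\rho$ removes the part $-\bar z/2\rho$ of $-v_\rho/\rho$. So \eqref{z}, \eqref{r} and Lemma \ref{vanish} give
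$$w_\rho=iw-\frac w{2\rho}+i\Gamma|w|^2w+\rho^{-2}ZY+\cO(3/2).$$
Let $\Phi=\rho^{-3/2}e^{-i\rho}Y$. In the coordinates $(t,\eta)$ we have $\p_\rho=\cosh\eta\,\p_t$ and $Z=\p_\eta+t\tanh\eta\,\p_t$. Hence
$$
\p_t(a-\rho\tanh\eta\,\Phi)=\frac{i\Gamma}t|a|^2a+\frac{\p_\eta\Phi-\tanh\eta\,\Phi+\rho^{1/2}\cO(3/2)}{\cosh\eta}.
$$
We have $\|h\|_{L^2_\eta}\la t^{-1/2}\|h\|_{L^2_x}$. Therefore $\|\Phi\|_{L^2_\eta}\la\e t^{-2}$, while $|\rho\Phi|\la\e t^{-1/2}$. Also $\p_\eta a=Za-\rho\tanh\eta\,a_\rho$, so $\|\p_\eta a\|_{L^2_\eta}\la\e$.

Average the equation in $\eta$ against a bump function, supported in an interval of length $t'^{-1/2}$ which contains the given ray and lies in $\cR$. This changes $a$ and $|a|^2a$ by $\la\e t^{-1/4}$. After an integration by parts in $\eta$, the time integral of the last fraction is also $\la\e t^{-1/4}$. Thus $a$ solves the integral form of $\dot a=i\Gamma|a|^2a/t$ up to $O(\e t^{-1/5})$, and \eqref{step} follows.
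\end{proof}

Let $t_\eta\ge t_0$ be the first time at which the ray $\eta$ is in $\cR$. Then $e^{2|\eta|}\lesssim t_\eta^\theta$. By \eqref{data} or Lemma \ref{cone}, $|a(t_\eta,\eta)|\lesssim\e t_\eta^{-1/5}$. Summing \eqref{step} dyadically,
\begin{equation}\label{a1}
|a(t,\eta)|\lesssim\e t_\eta^{-1/5}\lesssim\e e^{-10|\eta|}.
\end{equation}
Let kink $j$ bound the sector. If $|\eta-y_j|^{-1}\ge t_0$, we may start the summation at that time instead, when $d=O(1)$ and Lemma \ref{vanish} applies. Together with \eqref{a1} this gives
\begin{equation}\label{a2}
|a(t,\eta)|\lesssim\e|\eta-y_j|^{1/5}\qquad\text{if } t\,|\eta-y_j|\ge1 .
\end{equation}
In $\cR$, \eqref{z} gives $|\p^{\le2}v|\lesssim\cosh^2\eta\,|z|+\e t^{-1+C\theta}$. Outside $\cR$ we have Lemma \ref{cone}, and near the kinks we have \eqref{ell}. Hence $\|\p^{\le2}u\|_{L^\infty}\lesssim\e t^{-1/2}$, and \eqref{B1} is improved.

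\section{Crossing a sector}\label{seccross}

\subsection{Incoming and outgoing amplitudes}
Set
$$D=(\log T)^2,\qquad \tau_*=D^{3/2},\qquad t_1=\max(t_0,D^2).$$
Then $t_1\le T-1$, and the strips $|\xi_j-\beta_j|\le D$ are disjoint for $t\ge t_1$. By \eqref{data} or Proposition \ref{sob},
\begin{equation}\label{start}
\|(t_1+\jb x)^2\p^{\le N}u(t_1)\|_{L^2}\lesssim\e D^C .
\end{equation}
On a line $\xi_j=\xi$ of strip $j$, and for $\Im\omega>0$, define
$$
\widehat h(\omega,\xi)=\int_{t_1<t<T}e^{i\omega(\tau_j-\tau_*)}h\,d\tau_j,\qquad T_j(\xi)=\frac T{\cosh y_j}-\xi\tanh y_j-\tau_* .
$$
On this segment $\tau_j-\tau_*\approx t$, and $T_j(\xi)$ is its final value. With $k_j^+=k_j$ and $k_j^-=k_{j-1}$, put
$$
\In_j^\pm=\pm\widehat{u_{\xi_j}}-ik_j^\pm\widehat u,\qquad \Out_j^\pm=\mp\widehat{u_{\xi_j}}-ik_j^\pm\widehat u\qquad\text{at }\xi_j=\beta_j\pm D .
$$
A holomorphic function on $\Im\omega>0$ is \emph{good} if it is $O(\e D^C\jb\omega^C)$. By \eqref{trace}, $\In_j^\pm$ and $\Out_j^\pm$ are good.

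Let $\cJ(a)$ be the class of holomorphic functions bounded by $C'(\jb\omega+1/\Im\omega)^{C'}e^{-a\Im\omega}$, where $C'$ may depend on $T$. By the Paley--Wiener theorem they are transforms of distributions supported in $[a,\infty)$. The class is stable under $\p_\omega$ and under multiplication by $\cJ(0)$. Boundary terms at $t=T$ will lie in these classes, and will never need to be estimated. We write $\equiv$ for equality modulo $\cJ(T_j(\xi))$, where $\xi_j=\xi$ is the line carrying the left-hand side.

\begin{prop}\label{transfer}
For $1\le j<n$ there is a holomorphic function $\mathsf E$, with $|\mathsf E|\le2$, such that
\begin{equation}\label{tr}
(k_j\p_\omega\In_j^+)(\omega)\equiv\mathsf E(\omega)\,(k_j\p_\omega\Out_{j+1}^-)(\Omega_{\Delta_j}(\omega))+\mathrm{good}.
\end{equation}
For $j=n$ this holds without the first term on the right. The symmetric statements hold for $\In_j^-$ and $\Out^+_{j-1}$.
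\end{prop}

The proof occupies the rest of this section. We work in sector $j$, with $m=1$, $(\tau,\xi)=(\tau_j,\xi_j)$ and $\xi_0=\beta_j+D$. Let $y=\eta-y_j$, $\Omega=\Omega_y$, $\kappa=\kappa_y$. The sign $\la$ now allows a factor $\jb\omega^C$, and we omit factors of $\e$ in intermediate bounds. The free wave
$$\psi=e^{i\omega(\tau-\tau_*)+ik(\xi-\xi_0)}$$
satisfies, for $t\ge t_1$,
\begin{equation}\label{psi}
|\psi|\le e^{-c(\xi-\xi_0)\Im k}\ \ (\xi\ge\xi_0),\qquad|\psi|\le e^{2(\xi_0-\xi)\Im k}\ \ (\xi\le\xi_0).
\end{equation}
Moreover $P(\psi h)=\psi\cL h$, where in $\cR$
$$\cL=\p_\rho^2+\rho^{-1}\p_\rho-\p_\perp^2+2i(\Omega\p_\rho-\kappa\p_\perp).$$
We will construct an approximate solution $\Psi=\psi e^{i\Theta}q$ of $P\Psi=\cN'(v)\Psi$, and test \eqref{eqY} against it.

Let $\chi=\chi_-\chi_+$, where
$$\chi_-=\chi_*\big(t^{-3/5}(x-\bar X_j)\big),\qquad\chi_+=\chi_*\big(t^{-3/5}(\bar X_{j+1}-x)\big).$$
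If $j=n$, take instead $\chi_+=\chi_*(8t^{\theta-1}(t-x))$. We call \emph{edge} the part of the sector where $\chi\ne1$. By Lemmas \ref{cone} and \ref{vanish},
\begin{equation}\label{edge}
\|v\|_{L^\infty({\rm edge})}\la t^{-7/10},\qquad\|v\|_{L^2({\rm edge})}\la t^{-2/5},
\end{equation}
with derivatives. So quadratic terms on the edge are $\cO(11/10)$. On the support of $\chi$, $g$ is smaller than any power of $t^{-1}$, $y\la\xi/t$, and
\begin{equation}\label{sizes}
t^{-2/5}\lesssim d/t\lesssim y\la1,\qquad|z|\la(y/t)^{1/2},\qquad\|z/d\|_{L^2}\la t^{-1}.
\end{equation}
Since $\p_\perp=\sinh y\,\p_\tau+\cosh y\,\p_\xi$, summing the second bound in \eqref{Y} over dyadic $X$ gives, on the same set,
\begin{equation}\label{gain}
y^{-1/2}\big(|r|+|r_\rho|+|\p_\perp^2z|\big)=\cO(1).
\end{equation}

\subsection{The oscillating correction}
We look for homogeneous polynomials $q_1,q_2,q_3$ in $(z,\bar z)$, of degrees $1,2,3$, and a coefficient $\gamma$, such that
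$$\mathcal M=(\cX^2+2i\Omega\cX+\gamma E-\cN'(v))(1+q_1+q_2+q_3)$$
vanishes to third order. The leading part of $\cX^2+2i\Omega\cX$ multiplies $z^a\bar z^b$ by $-l(l+2\Omega)$, where $l=a-b$. We solve degree by degree, dividing by these factors. The only monomial with $l=0$ is $|z|^2$, and it determines $\gamma$. One finds
$$
q_1=\frac{i\alpha z}{2\Omega+1}+\frac{i\alpha\bar z}{2\Omega-1},\qquad\gamma=\frac32\alpha'+\alpha^2+\frac{2\alpha^2}{4\Omega^2-1}.
$$
The new divisors are $\Omega\pm1$ in $q_2$, and $2\Omega\pm1$, $2\Omega\pm3$ in $q_3$. The last ones can vanish for real $\omega$, and we replace them by $2\Omega\pm3+it^{-1/5}$. Set
$$q=1+\chi(q_1+q_2+q_3).$$

By \eqref{Om}, $|\Omega\pm1|\ge y^2/2$. If $|2\Omega\pm1|\le1/2$, then $\sin\zeta_2\gtrsim1$, so that $\Im\Omega\gtrsim y$ and $|\kappa|\gtrsim1$. Hence $q$ is holomorphic in $\omega$, $|\p^{\le2}q|\lesssim(t\jb\omega)^C$, and
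\begin{equation}\label{gk}
|\gamma/\kappa|\lesssim1+y^{-1}\qquad\text{for all }\Im\omega>0 .
\end{equation}

\begin{lem}\label{floquet}
If $\Im k\le1/D$, then $|\p^{\le1}q|\la1$, $\|q_\perp\|_{L^2}\la t^{-9/10}$, and
$$(\cL+\chi\gamma E-\cN'(v))q=\cF+\cO(11/10).$$
Here $\cF$ is supported in the sector and, with derivatives,
\begin{equation}\label{F}
\|\cF\|_{L^2}\la t^{-2/5},\quad\|d^{1/2}\cF\|_{L^2}\la t^{-1/10},\quad\|\varpi\cF\|_{L^2}\la t^{-1},\quad P\cF=\cO(11/10).
\end{equation}
\end{lem}

\begin{proof}
Now $|\Re\Omega|\ge|\cos\zeta_2|\ge3/4$, so the divisors $2\Omega\pm1$ are harmless. We have $\p_y\Omega=\kappa$ and $|\kappa|/|\Omega\pm1|=|\Omega\mp1|/|\kappa|\la y^{-1}$. The coefficients $b_l$ of $\chi q_l$ therefore satisfy
$$|b_1|\la1,\qquad|b_2|\la y^{-2},\qquad|\kappa b_2|\la y^{-1},\qquad|b_3|\la y^{-2}t^{1/5}.$$
For $b_1$ and $b_2$, each $\p_\rho$ gains $t^{-1}$ and each $\p_\perp$ gains $d^{-1}$. For $b_3$, each derivative gains $t^{-3/5}$. With \eqref{r} and \eqref{sizes}, this gives the bounds on $q$. By \eqref{edge},
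\begin{gather*}
(\cL+\chi\gamma E-\cN'(v))q=\chi\mathcal M-2\alpha(1-\chi)v+e_1+e_2+e_3+\cO(11/10),\\
e_l=\cL(\chi q_l)-\chi(\cX^2+2i\Omega\cX)q_l .
\end{gather*}

\emph{The term $\chi\mathcal M$.} Its part of order at least four is $\la y^{-2}t^{1/5}|z|^4\la t^{-9/5}$, hence $\cO(13/10)$. The modified divisors leave cubic terms bounded by
$$\big(1+|\Omega^2-1|^{-1}\big)\,\frac{t^{-1/5}\,|z|^3}{|2\Omega\pm3+it^{-1/5}|}.$$
Where $|2\Omega\pm3|\ge1/2$ this is $\cO(6/5)$, because $\|y^{-2}z^3\|_{L^2}\la t^{-1}$. Elsewhere the first factor is bounded, and the monotone function $\Re\Omega=\cosh(y+\zeta_1)\cos\zeta_2$ satisfies $|\p_y\Re\Omega|\gtrsim1$. As $\Im\Omega>0$, the $L^2_x$ norm there is $\la t^{-3/2}t^{1/2}t^{-1/10}=t^{-11/10}$.

\emph{The term $e_2$.} By \eqref{z} and the chain rule,
\begin{multline*}
|e_2|\la y^{-2}|z|\big(|r|+|r_\rho|+|\p_\perp^2z|\big)+y^{-2}\big(r^2+|z_\perp|^2\big)\\+y^{-1}|z||z_\perp|+(yd)^{-1}|z|(|z|+|r|).
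\end{multline*}
Since $y^{-3/2}|z|\la t^{-1/10}$, the first term is $\cO(11/10)$ by \eqref{gain}. The second is $\cO(6/5)$ by \eqref{r}. The last two are $\cO(13/10)$, since $y^{-1}|z|\la t^{-3/10}$.

\emph{The term $e_3$.} We have $y^{-2}t^{1/5}|z|^2\la t^{-2/5}$, so the terms linear in $r,r_\rho,z_\perp,\p_\perp^2z$ are $\cO(7/5)$. Those quadratic in $(r,z_\perp)$ are $\cO(17/10)$. When a derivative falls on $b_3$ we get $t^{-2/5}\|y^{-2}z^3\|_{L^2}\la t^{-7/5}$.

\emph{The linear terms.} Set $\cF=e_1-2\alpha(1-\chi)v$. Since $\p_\rho^2z=\cX^2z+ir+r_\rho$, the contribution of $b_1z$ to $e_1$ is exactly
$$
b_1\big(i(1+2\Omega)r+r_\rho+\rho^{-1}z_\rho-\p_\perp^2z-2i\kappa z_\perp\big)+2\p_\rho b_1\,z_\rho-2\p_\perp b_1\,z_\perp+(\cL b_1)z,
$$
and similarly for $\bar z$. Up to negligible terms containing $g$, this is a sum of terms $b\,\p^{\le3}Y$ with $|b|\la t^{-1}$, and $b\,\p^{\le2}v$ with $|b|\la d^{-1}$. Each derivative of $b$ gains $t^{-3/5}$. So $\|e_1\|_{L^2}\la t^{-1}$, and $Pe_1=\cO(3/2)$ by \eqref{eqv} and \eqref{eqY}.

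For $(1-\chi)v$, the first three bounds in \eqref{F} follow from Lemmas \ref{cone} and \ref{vanish}. Finally,
$$P((1-\chi)v)=(1-\chi)(\cN(v)+g)-2\chi_\rho v_\rho+2\chi_\perp v_\perp-(\Box\chi)v .$$
This is $\cO(11/10)$ by \eqref{edge} and \eqref{r}, since $|\chi_\rho|\la t^{-1}$, $|\chi_\perp|\la t^{-3/5}$ and $|\Box\chi|\la t^{-6/5}$.
\end{proof}

\subsection{The phase correction}

\begin{lem}\label{phase}
There is a function $\Theta$, holomorphic in $\Im\omega>0$, with $|\Theta|\lesssim\e$ and $|\p^{\le2}\Theta|\lesssim(t\jb\omega)^C$. It vanishes to the left of the support of $\chi$, and equals a constant $\Theta_\infty(\omega)$ to its right. If $\Im k\le1/D$, then $|\p\Theta|+|\Box\Theta|\la t^{-1}$ and
\begin{equation}\label{Th}
\Theta_\rho,\qquad\Box\Theta,\qquad2\kappa\Theta_\perp-\chi\gamma E\qquad\text{are all }\cO(11/10).
\end{equation}
\end{lem}

\begin{proof}
We first construct an almost conserved current. From $E_\rho=2v_\rho r$,
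$$
\rho^{-1}\p_\rho(\rho E)=2v_\rho\p_\perp^2v+2v_\rho g+\rho^{-1}\Big(v^2-v_\rho^2-2\int_0^v\cN\Big).
$$
The last bracket contains no term $|z|^2$. It is thus equal to $-\cX Q+O(|z|^4)$ for a real polynomial $Q=O(|z|^2)$. Let $J=J^\rho\p_\rho+J^\perp\p_\perp=J^0\p_t+J^1\p_x$, with $J^\rho=E+Q/\rho$ and $J^\perp=-2v_\rho v_\perp$. Then
$$
\operatorname{div}J=\rho^{-1}\p_\rho(\rho J^\rho)+\p_\perp J^\perp=O\big(|z_\perp|^2+|z||g|+\rho^{-1}(|z|^4+|z||r|)\big),
$$
whose $L^1_x$ norm on the support of $\chi$ is $\la t^{-2}$. Put $\lambda=\chi\gamma/(2\kappa)$, and
\begin{gather*}
\Theta_\infty=\int_\R\lambda J^0(T,x')\,dx',\qquad\tilde\Theta=\Theta_\infty-\int_x^\infty\lambda J^0(t,x')\,dx',\\
\Theta=\chi_-\tilde\Theta,\qquad\sigma=\int_x^\infty\operatorname{div}(\lambda J)\,dx' .
\end{gather*}
We have $\cosh\eta\,E\,dx\approx|a|^2d\eta$. So \eqref{gk}, \eqref{a1} and \eqref{a2} bound the contribution of $E$ to $\Theta$ by $C\e^2$. The contributions of $Q/\rho$ and $J^\perp$ are smaller, by \eqref{r} and \eqref{sizes}. The polynomial bounds on the derivatives are clear.

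Now let $\Im k\le1/D$. Then $|\lambda|\la(y+|k|)^{-1}$ by \eqref{dop}. A derivative $\p_\perp$ gains $d^{-1}$, while $\p_\rho\lambda$ gains $t^{-1}$ and is supported on the edge. By \eqref{edge} and \eqref{sizes},
$$
\|(y+|k|)\operatorname{div}(\lambda J)\|_{L^1}\la t^{-2}+t^{-1}t^{-4/5}+\|z/d\|_{L^2}\|z_\perp\|_{L^2}\la t^{-9/5},
$$
and the same bound holds for $\p_t\operatorname{div}(\lambda J)$. Hence
$$|\sigma|+|\sigma_t|\la\frac{t^{-9/5}}{\max(y,t^{-2/5})+|k|},\qquad\text{so that}\quad\chi_-\sigma,\ \chi_-\sigma_t=\cO(11/10).$$
By construction $\tilde\Theta_x=\lambda J^0$ and $\tilde\Theta_t=-\lambda J^1-\sigma$. That is,
\begin{gather*}
\tilde\Theta_\rho=-\lambda J^\perp-\sigma\cosh\eta,\qquad\tilde\Theta_\perp=\lambda J^\rho-\sigma\sinh\eta,\\
\Box\tilde\Theta=-\p_t(\lambda J^1)-\p_x(\lambda J^0)-\sigma_t .
\end{gather*}
Recall that $y^{-1}|\p^{\le1}z|\la t^{-3/10}$ and $|\p E|\la|z|(|r|+|z_\perp|)$. Therefore $\lambda J^\perp$, $\p(\lambda J)$ and $\chi Q/\rho$ are $\cO(13/10)$, and $|\p^{\le1}(\lambda J)|\la t^{-1}$. This proves the claims for all terms in which no derivative falls on $\chi_-$; replacing $\chi_-\chi\gamma E$ by $\chi\gamma E$ is allowed by \eqref{edge}.

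On the support of $\p\chi_-$ we have $y\approx t^{-2/5}$ and $|\kappa|\la t^{-2/5}+|k|$. There
$$
|\tilde\Theta|=\Big|\int_t^T\sigma(t',-\infty)\,dt'+\int_{-\infty}^x\lambda J^0\,dx'\Big|\la\frac{t^{-4/5}}{t^{-2/5}+|k|}.
$$
Hence $|\tilde\Theta\p\chi_-|\la t^{-1}$. The terms $\tilde\Theta\p_\rho\chi_-$, $\kappa\tilde\Theta\p_\perp\chi_-$, $\tilde\Theta\Box\chi_-$ and $\p\tilde\Theta\,\p\chi_-$ are $\la t^{-7/5}$ on an interval of length $t^{3/5}$. They are $\cO(11/10)$.
\end{proof}

\subsection{Proof of Proposition \ref{transfer}}
Let $\Psi=\psi e^{i\Theta}q$ and
$$\Sigma=\{t_1<t<T,\ \xi>\xi_0,\ \xi_{j+1}<\beta_{j+1}-D\},$$
the last condition being dropped if $j=n$. Since $t_1^{3/5}\gg D$, we have $\Psi=\psi$ near and beyond the left side of $\Sigma$, and $\Psi=e^{i\Theta_\infty}\psi$ near and beyond its right side.

\medskip\noindent\emph{Step 1: $\iint_\Sigma Y\,(P-\cN'(v))\Psi$ is good.}
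Suppose first that $\Im k\ge1/D$. Where $\chi_-=0$ the integrand is $O(|\psi vY|)$, and we use \eqref{psi} and \eqref{trace}. Elsewhere $|\psi|\lesssim\exp(-ct^{3/5}/D)$, and polynomial bounds on the other factors suffice.

Suppose now that $\Im k\le1/D$. By \eqref{trace} we may integrate over the whole slab $t_1<t<T$. Let $\Psi_0=\psi e^{i\Theta}$. Then
\begin{multline*}
\Psi_0^{-1}(P-\cN'(v))\Psi=(\cL-\cN'(v))q+2i(\Theta_\rho q_\rho-\Theta_\perp q_\perp)\\+q\big(2\kappa\Theta_\perp-2\Omega\Theta_\rho+i\Box\Theta-\Theta_t^2+\Theta_x^2\big).
\end{multline*}
By Lemmas \ref{floquet} and \ref{phase}, this is $\cF+\cO(11/10)$. The remainder is integrable against $Y$ when $\theta$ is small, by \eqref{Y}.

For $\iint\Psi_0\cF Y$, express $\cF Y$ by \eqref{NF}. The function $\Psi_0$ is bounded to the right of kink $j$, and grows at an exponential rate $O(1/D)$ to its left. The kernel $\mathcal K$ absorbs this growth. Also $|P\Psi_0|\la t^{-1}|\psi|$. We integrate the term $\Psi_0PB(\cF,Y)$ by parts. By \eqref{F}, the boundary terms are $\la\e t^{-2/5}$ and the integrand in time is $\la\e t^{-7/5}$. The terms containing $P\cF$ are integrable by \eqref{F}. Those containing $\cF$ and $PY=\cN'(v)Y+Zg$ are bounded in $L^1_x$, by Lemma \ref{vanish} and with derivatives understood, by
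$$t^{-1+C\theta}\|d^{1/2}\cF\|_{L^2}\|Y\|_{L^2}+\|\varpi\cF\|_{L^2}\|\varpi^{-1}Zg\|_{L^2}.$$
This is integrable too, since $\varpi^{-1}Zg=\cO(1/2)$.

\medskip\noindent\emph{Step 2: Green's formula.}
Integrate $\Psi PY-YP\Psi$ over $\Sigma$. There $Zg$ is negligible, because $e^{-\nu cD}$ is smaller than any power of $T^{-1}$. The boundary term at $t=t_1$ is good, by \eqref{start} and the same two cases as in Step 1. On the side $t=T$ we have $|\psi|\le e^{-T_j(\xi_0)\Im\omega}$, so that term is in $\cJ(T_j(\xi_0))$.

In the frame $(\tau',\xi')$ of kink $j+1$ we have $\omega\tau+k\xi=\Omega\tau'+\kappa\xi'$, where now $y=\Delta_j$. Hence
\begin{equation}\label{gf}
(\widehat{Y_\xi}-ik\widehat Y)(\omega,\xi_0)\equiv\mathsf E\,(\widehat{Y_{\xi'}}-i\kappa\widehat Y)(\Omega,\beta_{j+1}-D)+\mathrm{good},
\end{equation}
with
$$\mathsf E=\exp i\big(\Theta_\infty+(\Omega-\omega)\tau_*+\kappa(\beta_{j+1}-D)-k\xi_0\big).$$
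We have $\Im\kappa\lesssim\Im k\lesssim\Im(\Omega-\omega)$ and $\tau_*\gg D$. So $|\mathsf E|\le e^{|\Theta_\infty|}\le2$.

Finally, $Y=\tau v_\xi+\xi v_\tau$ and $Y_\xi=\tau(v_{\tau\tau}+v-Pv)+v_\tau+\xi v_{\tau\xi}$. Integrate by parts in $\tau$, and use \eqref{trace} and \eqref{start}. Since $k\p_\omega k=\omega$,
$$\widehat{Y_\xi}-ik\widehat Y\equiv ik^2\p_\omega\widehat v-k\p_\omega\widehat{v_\xi}+\mathrm{good}=-k\p_\omega(\widehat{v_\xi}-ik\widehat v)+\mathrm{good}.$$
The same identity holds on the right side of $\Sigma$, and $v=u$ on both lines. The terms discarded on the right side remain admissible after composition with $\Omega$. Indeed, by \eqref{dop} and because $\cosh y_{j+1}<e^{\Delta_j}\cosh y_j$,
\begin{equation}\label{junk}
h\in\cJ(T_{j+1}(\xi'))\ \Longrightarrow\ h\circ\Omega_{\Delta_j}\in\cJ(e^{\Delta_j}T_{j+1}(\xi'))\subset\cJ(T_j(\xi))
\end{equation}
for all lines of the two strips. So \eqref{gf} gives \eqref{tr}. The statement for $\In_j^-$ follows by reflection.\qed

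\section{Local decay estimate}\label{secloc}

\begin{prop}\label{local}
Under \eqref{B1} and \eqref{B2}, $\|t\varpi\,\p^{\le10}u\|_{L^2([t_0,T]\times\R)}\lesssim\e T^{\theta/2}$.
\end{prop}

\subsection{Scattering at a kink}
In strip $j$, \eqref{equ} and \eqref{lines} give
$$u_{\tau\tau}-u_{\xi\xi}+V^D(\xi-\beta_j)u=F,\qquad|F|\lesssim u^2+t^{-1+2\theta}|u|+\ell^2 .$$
By \eqref{trace} and \eqref{ell}, $\int t|F|\,d\tau\lesssim\e D^C$ on each line of the strip. Let $G$ be centered at $\beta_j$. Apply Green's formula on the strip, for $t_1<t<T$, with the test function $e^{i\omega(\tau'-\tau_*)}G(\omega;\xi,\xi')$. Since $\p_{\xi'}G=\pm ik_j^\pm G$ on the two sides, we obtain
\begin{equation}\label{rep}
\omega^2\widehat u(\omega,\xi)\equiv\sum_\pm\omega^2G(\omega;\xi,\beta_j\pm D)\,\In_j^\pm(\omega)+\mathsf R(\omega,\xi).
\end{equation}
The term at $t=T$ is in $\cJ(T_j(\xi))$, by Lemma \ref{green} and because $T_j$ is $1$-Lipschitz. The term $\mathsf R$ comes from $F$ and from $t=t_1$. By Lemma \ref{green} and \eqref{start}, $|\p_\omega\mathsf R|\lesssim\e(D\jb\omega)^C\Lambda_j$.

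\subsection{The iteration}
We have $\Out_j^\pm=-\In_j^\pm-2ik_j^\pm\widehat u$. Differentiate this identity, use \eqref{rep}, and insert the result in \eqref{tr}. Recall that the undifferentiated amplitudes are good. The frequency $\omega_1$ of the step $j\to j\pm1$ stays away from $0$ by \eqref{dop}, so dividing by $\omega_1^2$ is harmless. Using \eqref{junk} and $|\kappa/k|\lesssim\Lambda_j(\omega)$, we find
\begin{equation}\label{iter}
\p_\omega\In_j^\pm(\omega)\equiv\sum_{\iota\in\{+,-\}}\mathsf M^\iota(\omega)\,(\p_\omega\In_{j\pm1}^\iota)(\omega_1)+O\big(\e(D\jb\omega)^C\Lambda_j(\omega)\Lambda_{j\pm1}(\omega_1)\big).
\end{equation}
All terms are holomorphic. For the two outermost amplitudes, the sum and the last factor are absent. By Lemma \ref{green},
$$|\mathsf M^\iota|\le CD^C\Lambda_j(\omega),\qquad\text{and}\qquad|\mathsf M^\iota|\le C\Lambda_j(\omega)\quad\text{if }|\omega_1|\ge C,$$
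with $C$ independent of $N$ and $\delta$.

Iterate \eqref{iter} $s=\lceil\delta\log T\rceil$ times. Along each walk $ce^{cl}\jb\omega\le|\omega_l|\le C^l\jb\omega$ for $l\ge1$, so the factor $D^C$ occurs a bounded number of times. In the last terms, $\p_\omega\In$ is evaluated at $|\omega_s|\gtrsim T^{c\delta}$. There we integrate by parts $\lceil C/\delta\rceil$ times in $\tau$ in the definition of $\p_\omega\In$, which is possible if $N$ is large. The boundary terms at $T$ are discarded as before. Those at $t_1$ are good by \eqref{start}, and the remaining integral is good by Proposition \ref{sob}. Returning to \eqref{rep}, we conclude that $\p_\omega(\omega^2\widehat u)\equiv h$, where $h$ is holomorphic and
$$|h(\omega)|\lesssim\e T^{C\delta}\jb\omega^C\sum_{\rm walks}\ \prod_l\Lambda_{j_l}(\omega_l).$$
The sum runs over the walks of length at most $s$ starting from $j$.

By Lemma \ref{product}, $\jb\omega^{-C}h$ has $L^2$ norm $O(\e T^{C\delta})$ on $\Im\omega=1/T$. By Plancherel's theorem and the support property of $\cJ$, the function $(\tau-\tau_*)u_{\tau\tau}$ on the open segment $t_1<t<T$ is the restriction of a distribution of norm $O(\e T^{C\delta})$ in $H^{-C}(\R)$. Its $H^{N/2}$ norm on the segment is $O(\e T^C)$. Choose $\delta$ with $C\delta\le\theta/8$, and interpolate on the segment. For $N$ large we obtain
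\begin{equation}\label{utt}
\|t\varpi_j(u_{\tau\tau},u_{\tau\tau\tau})\|_{L^2([t_1,T]\times\R)}\lesssim\e T^{\theta/4},
\end{equation}
the region outside the strip being negligible.

\subsection{The zero frequency}
Let $c=\tanh y_j$, $H=H_j(\xi-\beta_j)$ and $\bar\p=\p_x/\cosh y_j=\p_\xi-c\p_\tau$. Let $L=-\bar\p^2+U''(H)$, acting at fixed $t$. Then \eqref{equ} reads
\begin{equation}\label{ellip}
Lu=2c\,\bar\p u_\tau-(1-c^2)u_{\tau\tau}+\tilde F,\qquad\|t\varpi_j\p^{\le1}\tilde F\|_{L^2_{t,x}}\lesssim\e,
\end{equation}
by \eqref{B1}, \eqref{B2} and \eqref{lines}. Since $0$ is a simple isolated eigenvalue of $L$ and $\nu$ is small,
$$\inf_a\|\varpi_j(w-aH')\|_{H^1}\lesssim\|\varpi_jLw\|_{H^{-1}} .$$
Call a term acceptable if its product with $t\varpi_j$ is $O(\e T^{\theta/4})$ in $L^2_tH^1_x$. Differentiating \eqref{ellip} in $\tau$ and using \eqref{utt}, we get $u_\tau=b(t)H'$ up to an acceptable term. Since $L((\xi-\beta_j)H')=-2H''$, \eqref{ellip} then gives $u=a(t)H'-cb(t)(\xi-\beta_j)H'$ up to an acceptable term.

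These leading terms are the Cauchy data of the translation and boost modes of the frozen kink. The symplectic form is nondegenerate on their span. By \eqref{orth}, \eqref{mu} and \eqref{lines}, the symplectic products of $(u,u_t)$ with these modes are $O(t^{-1+2\theta}\ell)$. Hence $\|t(a,b)\|_{L^2_t}\lesssim\e T^{\theta/4}$, and the same bound follows for $\|t\varpi_ju\|_{L^2_{t,x}}$. The interval $[t_0,t_1]$ contributes $O(\e D^C)$. Interpolation restores the ten derivatives, and Proposition \ref{local} is proved.

\subsection{Proof of Theorem \ref{main}}
Proposition \ref{local} applies with any $S\in[t_0+1,T]$ in place of $T$, so it improves \eqref{B2}. Sections \ref{secprel} and \ref{secp} improve \eqref{B1}. Thus both hold for all times. By \eqref{ell} and \eqref{mu}, $c(t)\to c^\infty$ and $X(t)-c^\infty t\to b^\infty$, and \eqref{lines} holds for the limiting lines. So $\phi_{\rm rad}-u$ and its first derivatives are $O(\e t^{-1+2\theta})$. This gives the first two assertions.

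Sections \ref{secprel} to \ref{secp} use the frozen lines only through \eqref{lines}. They therefore apply on $[t_0,\infty)$ with the limiting lines. In each sector, \eqref{step} shows that $a\,e^{-i\Gamma|a|^2\log\rho}$ converges to a continuous function $W_j(\eta)$, with error $O(\e t^{-1/5}\log t)$ in $\cR$. By the support of $v_j$, $W_j$ vanishes outside the limiting range of $\eta$ of sector $j$. Put $W=\sum_jW_j$. In $\cR$ we have $v=\Im w+O(\e t^{-1+C\theta})$, which gives \eqref{asym}. Outside $\cR$ both sides of \eqref{asym} are $O(\e t^{-2/3})$, by Lemma \ref{cone} and \eqref{a1}.\qed

\appendix
\section{Auxiliary estimates}

\subsection{A smoothing estimate}

\begin{lem}\label{smooth}
Let $(\tau,\xi)$ be a Lorentz frame of bounded rapidity. If $Pw=F_1+\p_\xi F_2$ for $t_0<t<S$, then, with all norms taken on this slab,
\begin{multline*}
\|(w,w_t)\|_{L^\infty_t(H^1\times L^2)}+\|w_\xi\|_{L^\infty_\xi L^2_\tau}\\
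\lesssim\|(w,w_t)(t_0)\|_{H^1\times L^2}+\|F_1\|_{L^1_tL^2_x}+\|(F_2,\p_\xi F_2)\|_{L^1_\xi L^2_\tau}+\|F_2\|_{L^\infty_tL^2_x}.
\end{multline*}
\end{lem}

\begin{proof}
For free waves, the norms $H^s\times H^{s-1}$ in the two frames are equivalent. By Plancherel's theorem in $\tau$, a free wave $\varphi$ of unit norm in $L^2\times H^{-1}$ satisfies $\|\p_\xi\jb{\p_\xi}^{-1}\varphi\|_{L^\infty_\xi L^2_\tau}\lesssim1$. With Minkowski's inequality this treats the data and $F_1$.

The energy produced by $F_2$ is estimated by duality, through $\iint\varphi\,\p_\xi F_2$. For the high $\xi$-frequencies of $\varphi$ the last bound applies directly. For the low ones we first integrate by parts, and bound the boundary terms by $\|F_2\|_{L^\infty_tL^2_x}$.

For the second norm, extend $F_2$ by zero. This changes the data by $O(\|F_2(t_0)\|_{L^2})$. After a Fourier transform in $\tau$, the $\xi$-derivative of the retarded kernel is $\mp\frac12e^{ik|\xi-\xi'|}$, which is bounded. We apply this to the source $\p_\xi F_2$ restricted to the slab, which lies in $L^1_\xi L^2_\tau$.
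\end{proof}

\subsection{Proof of Corollary \ref{pure}}
Let $h=\phi_*-\cH_{(c,b+ct)}$, so that $\|(h,h_t)\|_{H^1\times L^2}\lesssim e^{-at}$ for some small $a>0$. For $l\ge1$ we have $\|(\Box+1)h\|_{H^l}\lesssim\|h\|_{H^l}+e^{-at}$. Duhamel's formula from $t=+\infty$ and induction give exponential decay in every $H^l\times H^{l-1}$.

Let $M$ be as in the proof of Proposition \ref{sob}, and let $w_R=((t+\jb x)^{-1}+R^{-1})^{-2}$. Let $\cE_R$ be the square root of the total $(\Box+M)$-energy of the functions $w_R\p_x^lh$, $l<N$. The terms localized near the kinks are $O(t^2e^{-at})$ by the unweighted bounds. Hence $|\dot\cE_R|\lesssim t^{-1}\cE_R+t^2e^{-at}$, uniformly in $R$. Since $\cE_R\lesssim R^2e^{-at}$, we can integrate from $+\infty$ and get $\cE_R\lesssim t^2e^{-at}$. Let $R\to\infty$. Then $\phi_*$ satisfies \eqref{data} with $\e\le\e_0/2$ at some large time $t_0$. On the fixed interval $[0,t_0]$, standard weighted energy estimates control $\phi-\phi_*$ by its initial size. So $\phi$ satisfies \eqref{data} as well.\qed

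\end{document}
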